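\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\def\RR{\mathbb R}\def\CC{\mathbb C}\def\NN{\mathbb N}\def\ZZ{\mathbb Z}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cB{\mathcal B}\def\cD{\mathcal D}
\def\cW{\mathcal W}\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cC{\mathcal C}
\def\cS{\mathcal S}\def\cQ{\mathcal Q}\def\cV{\mathcal V}
\def\ve{\varepsilon}\def\p{\partial}\def\bx{\mathbf x}
\def\Int{\operatorname{Int}}\def\supp{\operatorname{supp}}
\def\Div{\operatorname{div}}\def\tr{\operatorname{tr}}
\def\id{\mathrm{id}}\def\Id{\mathrm{Id}}

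\begin{document}

\title[Hyperbolic Bernoulli Hamiltonian diffeomorphisms]
{Hyperbolic Bernoulli Hamiltonian diffeomorphisms close to the identity on every compact symplectic manifold of dimension at least eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact connected symplectic manifold of dimension at least $8$ carries a $C^\infty$ Hamiltonian diffeomorphism which is Bernoulli, has no zero Lyapunov exponent, and lies in any given $C^\infty$ neighborhood of the identity. More generally, the number of Bernoulli components can be any $\ell\in\NN\cup\{\infty\}$. For $\ell=\infty$ the result also holds in dimension $6$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Main Result}

Call a conservative diffeomorphism \emph{nonuniformly hyperbolic} if, at almost every point, none of its Lyapunov exponents is zero. By Pesin's theory \cite{Pesin}, such a map has at most countably many ergodic components, and it is Bernoulli on each of them up to a finite permutation. In the volume preserving category this behavior occurs on every compact manifold of dimension at least two. Katok \cite{K} constructed hyperbolic Bernoulli maps on surfaces. Brin, Feldman and Katok \cite{BFK} and Brin \cite{B} obtained Bernoulli maps in higher dimensions, and Dolgopyat and Pesin \cite{DP} removed the last zero exponent. Chen, Hu and Yang \cite{CHY} proved that in dimension at least five such maps exist $C^\infty$ close to the identity, with any prescribed number of ergodic components.

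These questions come from Hamiltonian mechanics, and one would like to answer them there: \emph{does every compact symplectic manifold carry a hyperbolic Bernoulli Hamiltonian diffeomorphism?} Above dimension two the constructions just mentioned do not apply, for three reasons. They identify the manifold with a cube up to a null set, which symplectic rigidity forbids in general. They use skew products, which are usually not symplectic. And they remove a single zero exponent, whereas symplectic exponents come in pairs and the center bundle is at least two-dimensional.

We recall the closest symplectic results known to us. The method of Anosov and Katok \cite{AK} gives ergodic Hamiltonian diffeomorphisms in the presence of a suitable torus action, for instance on toric manifolds (Le Roux and Seyfaddini \cite{LS}); it does not produce hyperbolicity. Berger and Turaev \cite{BT} found area preserving maps of positive metric entropy $C^\infty$ close to the identity, whose chaotic region is an island. Berger, Gourmelon and Helfter \cite{BGH} obtained hyperbolic ergodic maps near the identity which preserve \emph{some} smooth volume, and they ask whether their renormalization method has a symplectic version. Marin \cite{Marin} removed zero exponents by $C^r$ perturbations in a class of partially hyperbolic symplectomorphisms with two-dimensional center. In the other direction, Bochi \cite{Bochi} showed that zero exponents are present for $C^1$ generic symplectomorphisms that are not Anosov.

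We answer the question in all dimensions from eight on, together with the refinements of \cite{CHY}. We write $\phi_H$ for the time-one map of the vector field $X_H$ defined by $\iota_{X_H}\omega=-dH$, and $m$ for the symplectic volume.

\begin{thmx}\label{ThmA}
Let $(\cM,\omega)$ be a compact connected symplectic manifold of dimension $2n\ge 8$, with or without boundary. Given $\ve>0$, $r\in\NN$ and $\ell\in\NN\cup\{\infty\}$, there is a $C^\infty$ diffeomorphism $F$ of $\cM$ such that:
\begin{enumerate}
\item $F$ is Hamiltonian; in fact $F=\phi_K\circ\phi_H$, where $H,K\in C^\infty(\cM)$ vanish to infinite order on $\p\cM$;
\item all $2n$ Lyapunov exponents of $F$ are nonzero $m$-almost everywhere;
\item $F$ has exactly $\ell$ ergodic components, each is open up to a null set, and $F$ is Bernoulli on each;
\item $\operatorname{dist}_{C^r}(F,\id)\le\ve$.
\end{enumerate}
If $2n=6$, the same holds for $\ell=\infty$.
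\end{thmx}

Nothing is assumed about the topology of $\cM$, the class $[\omega]$, or the existence of symmetries. To our knowledge, even the existence of an ergodic Hamiltonian diffeomorphism has not appeared in the literature in this generality. The case $\ell=\infty$ is the Hamiltonian form of Hu's conjecture, whose volume preserving form is the subject of \cite{CHY}. Our method does not reach finite $\ell$ in dimension $6$, nor dimensions $2$ and $4$; see Remark~\ref{rem:dim}.

\subsection{Key Reduction and Strategy of Proof}

We replace the cube by a domain which is flexible enough to fill any symplectic manifold and which carries a hyperbolic flow. Fix a closed orientable hyperbolic surface $\Sigma$. For $n\ge3$ let
\[
\cN=T^*\Sigma\times\CC^{n-3}\times\CC,
\]
with the product symplectic form and with points $(\xi,y',\zeta)$. For $\rho>0$ and a smooth closed disc $D\subset\CC$, define the \emph{box}
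\[
\cB(\rho,D)=\{|\xi|\le\rho^2,\ |y'|\le\rho,\ \zeta\in D\}.
\]

\begin{definition}[Chain of boxes]\label{def:chain}
A \emph{chain} is a finite or countable union $\cD=\bigcup_{j\ge1}\cB(\rho_j,D_j)$ such that
\begin{itemize}
\item $\bigcup_j\Int D_j$ is connected, and $\rho_j\to0$ if the union is infinite;
\item if $i<j$ and $D_i\cap D_j\neq\emptyset$, then $D_i\subset\Int D_j$ and $\rho_j\le\rho_i/2$.
\end{itemize}
An \emph{embedding} of $\cD$ is an injective map $\Psi:\cD\to\Int\cM$ whose restriction to each box extends to a symplectic embedding of a neighborhood of that box.
\end{definition}

A single box is a chain. The dynamical content of the paper is the following statement.

\begin{thmx}\label{ThmB}
Let $n\ge3$, and let $\Psi$ be an embedding of a chain $\cD$ in a compact symplectic manifold $\cM$ of dimension $2n$. Given $\ve>0$ and $r\in\NN$, there are $H,K\in C^\infty(\cM)$ such that, for $f=\phi_K\circ\phi_H$:
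\begin{enumerate}
\item $H$ and $K$ vanish with all their derivatives outside $\Psi(\cD)$;
\item all Lyapunov exponents of $f$ are nonzero almost everywhere in $\Psi(\cD)$;
\item the restriction of $f$ to $\Psi(\cD)$ is Bernoulli;
\item $\|H\|_{C^r}\le\ve$ and $\|K\|_{C^r}\le\ve$.
\end{enumerate}
\end{thmx}

In Section~\ref{sec:BtoA} we show that, for $n\ge4$, one chain fills any connected open set up to a null set. This reduces Theorem~\ref{ThmA} to Theorem~\ref{ThmB}. Embedding a hyperbolic system with trivial normal bundle is an idea of Brin \cite{B}. Joining Darboux charts by thin tunnels is familiar from symplectic packing; see Schlenk \cite{Sch}.

To prove Theorem~\ref{ThmB} we start with a map $f_0=\phi_H$ which moves $T^*\Sigma$ slowly along the geodesic flow. It has $2n-2$ zero exponents and many first integrals. Following the order of operations in \cite{DP}, we first create the exponents and then obtain ergodicity by much smaller perturbations.
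\begin{itemize}
\item[(i)] One perturbation, supported in a thin tube around a horocycle segment, splits all the central exponents away from zero on average. Second order computations of this kind go back to Shub and Wilkinson \cite{SW} and Dolgopyat \cite{D}, and the isotropic average we use has a counterpart for random maps in Dolgopyat and Krikorian \cite{DK}. The central exponents are not separated by any domination here, so their persistence is a real issue. We prove an inequality, over a finite time, that holds for a whole invariant class of fields of Lagrangian flags. This inequality survives all later perturbations.
\item[(ii)] Infinitely many further perturbations, each supported on its own orbit homoclinic to one closed geodesic, prescribe certain holonomies exactly. These holonomies are scattering maps in the sense of \cite{DLS}; compare Nassiri and Pujals \cite{NP}. We make them act ergodically on the center leaf of the closed geodesic. The density point theorem of Burns and Wilkinson \cite{BW} then gives ergodicity on larger and larger sets, and we pass to the limit as in \cite{AK}.
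\end{itemize}

\section{Theorem~\ref{ThmB} Implies Theorem~\ref{ThmA}}\label{sec:BtoA}

\subsection{Preliminaries from Symplectic Topology}

We use three standard facts. In (T1) and (T3), $O$ is a connected symplectic manifold of dimension $2n$ without boundary.
\begin{itemize}
\item[(T1)] If a compact set $S\subset O$ is homotopy equivalent to a compact set of dimension at most $2n-2$, then $O\setminus S$ is connected (Alexander duality).
\item[(T2)] A map which is a local diffeomorphism near a compact set, and is injective on that set, is injective on a neighborhood of it.
\item[(T3)] Let $J\subset\RR$ be a compact interval. Suppose an embedding $\{0\}\times J\to O$, where $\{0\}\times J\subset\CC^{n-1}\times\CC$, has been extended to a symplectic embedding near two disjoint end segments of $J$. Then it extends to a symplectic embedding of a neighborhood of $\{0\}\times J$ which agrees with the given ones near these segments.
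\end{itemize}
For (T3), extend the symplectic frames along the arc, using that the stabilizer of a vector in $\mathrm{Sp}(2n,\RR)$ is connected, and apply the relative Moser argument \cite[Chapter 3]{MS}.

\begin{prop}\label{prop:fill}
Let $O$ be a nonempty open subset of $\Int\cM$, where $\dim\cM=2n$.
\begin{enumerate}
\item If $n\ge3$, then $O$ contains countably infinitely many disjoint embedded boxes whose union has full volume in $O$.
\item If $n\ge4$ and $O$ is connected, then some chain embeds in $O$ with image of full volume.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The surface $\Sigma$ embeds in $\RR^3$, so $\Sigma\times\RR^{n-2}$ embeds in $\RR^n$ as an open set. The cotangent lift embeds $\cN$ in $\CC^n$. The box $\cB(\rho,\{|\zeta|\le\rho\})$ is symplectomorphic to the box with $\rho=1$, with its symplectic form multiplied by $\rho^2$. Hence every Darboux ball contains an embedded box which occupies a fixed fraction of it. Thus every nonempty open set contains finitely many disjoint embedded boxes which occupy a fixed fraction of its volume and leave a nonempty open remainder. Repeat in the remainder.

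(2) Write $\cN=T^*(\Sigma\times\RR^{n-3}\times\RR)$ and $\CC^n=T^*(\RR^{n-1}\times\RR)$, with $x=\operatorname{Re}\zeta$ the last base coordinate. For $A\subset\CC$, let $\Sigma\times A$ stand for $\{\xi=0,\ y'=0,\ \zeta\in A\}$. Let $L$ be the closed unit ball of $\RR^{n-1}$. Since $n-1\ge3$, there is an open embedding $\jmath:\Sigma\times\{q\in\RR^{n-3}:|q|<2\}\to L$. For a smooth positive function $\kappa(x)$, let $\Theta_\kappa$ be the cotangent lift of
\[
(\sigma,q,x)\longmapsto\big(\kappa(x)\,\jmath(\sigma,q/\kappa(x)),\,x\big),\qquad |q|<2\kappa(x).
\]
It is a symplectic embedding which sends $\Sigma\times\{x\}$ into $\kappa(x)L\times\{x\}$. When $\kappa$ is a constant $\rho$, it is the identity in $\zeta$, and it sends $\cB(\rho,D)$ into $\{|\cdot|\le R\rho\}\times D$ for a constant $R>1$ independent of $\rho$.

A \emph{cell} of scale $\rho$ and center $c\in\RR$ is a symplectic embedding $\psi$ into $O$ of a neighborhood of $\{|\cdot|\le R\rho\}\times\{|\zeta-c|\le3\rho\}$. We use the same word for the image of this compact set. The center can be changed at will by a translation. The \emph{core} of the cell is
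\[
\cB(\rho,\{|\zeta-c|\le\rho\})\cup\big(\Sigma\times[c-2\rho,c+2\rho]\big),
\]
embedded by $\psi\circ\Theta_\rho$. Its right and left \emph{ports} are the images under $\psi$ of $\rho L\times[c+2\rho,c+3\rho]$ and $\rho L\times[c-3\rho,c-2\rho]$. As in (1), there is $c_0>0$ such that every nonempty open subset of $O$ contains finitely many disjoint cells, of arbitrarily small scales, whose boxes occupy at least the fraction $c_0$ of its volume.

We construct inductively a compact set $Z\subset\cN$, a symplectic embedding $\Psi$ of a neighborhood of $Z$, and a cell $\psi$ of scale $\rho$ and center $c$, such that:
\begin{itemize}
\item[(a)] $Z$ is the union of a finite chain and $\Sigma\times[c,c+2\rho]$. The last disc $D$ of the chain contains the other discs and the point $c$, is symmetric about the real axis, and lies in $\{x<c+2\rho\}$.
\item[(b)] $\Psi=\psi\circ\Theta_\rho$ near $\Sigma\times\{c+2\rho\}$, and $\Psi(Z)$ meets the right port of $\psi$ only in the image of this set.
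\end{itemize}
The box of any one cell, together with $\Sigma\times[c,c+2\rho]$, starts the induction.

Given these data, let $S$ be the union of $\Psi(Z)$ and the right port. Choose disjoint cells $\psi_1,\dots,\psi_k$ in $O\setminus S$ whose boxes occupy at least the fraction $c_0$ of $O\setminus S$. Denote their scales by $\varrho_i$ and choose their centers $c<c_1<\dots<c_k$ far apart. Let $\psi_0=\psi$. Scaling $(\xi,y')$ to zero retracts $S$ onto a set of dimension at most $\max(4,n)\le2n-2$. By (T1), the complement of $S$ and the new cells is connected. So there are disjoint embedded arcs in this complement which prolong the real axis of the right port of $\psi_{i-1}$ smoothly to the real axis of the left port of $\psi_i$, for $i=1,\dots,k$.

Let $J_i\subset\RR$ be the closed interval between the cores of $\psi_{i-1}$ and $\psi_i$. Let $X_i\subset\CC^n$ be the union of $\{0\}\times J_i$ and the two sets that parametrize these ports. By (T3) and (T2), there is a symplectic embedding $\Xi_i$ of a neighborhood of $X_i$ which follows the $i$-th arc and agrees with $\psi_{i-1}$ and $\psi_i$ near the ports. Choose $\kappa$ on $J_i$ equal to the scales of the two cells near the two ends. Take it no larger than these scales along the ports, and so small elsewhere that all the sets $\kappa(x)L\times\{x\}$ lie in a small neighborhood of $X_i$.

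Extend $\Psi$ by $\Xi_i\circ\Theta_\kappa$ near $\Sigma\times J_i$ and by $\psi_i\circ\Theta_{\varrho_i}$ near the $i$-th core. These definitions agree near the junctions. The extension is injective on the union $Z'$ of $Z$, the new cores and the sets $\Sigma\times J_i$. By (T2) it is an embedding near $Z'$.

The union of $D$, the segment $[c,c_k]$ and the $k$ new round discs has arbitrarily small neighborhoods $D'$ which are smooth symmetric discs. If $D'$ and $\rho'$ are small, the box $\cB(\rho',D')$ lies in a small neighborhood of $Z'\cap\{x\le c_k+\varrho_k\}$. It is therefore in the domain of $\Psi$, and its image misses the right port of $\psi_k$. Append to the chain the $k$ new boxes and then $\cB(\rho',D')$, with $\rho'$ at most half of every previous scale. Now (a) and (b) hold for $Z'\cup\cB(\rho',D')$ and $\psi_k$.

Ports are null sets, so each step multiplies the uncovered volume by at most $1-c_0$. We let the scales tend to zero. The union of all the boxes is the required chain.
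\end{proof}

\subsection{Proof of Theorem~\ref{ThmA}}

If $\ell=\infty$ and $n\ge3$, take the boxes of Proposition~\ref{prop:fill}(1) in $\Int\cM$. If $\ell<\infty$ and $n\ge4$, take $\ell-1$ disjoint embedded boxes. Their complement is connected by (T1), and we fill it with a chain by Proposition~\ref{prop:fill}(2). In both cases we have $\ell$ disjoint embedded chains whose union has full volume. Each of them is open up to a null set.

Theorem~\ref{ThmB} gives functions $H_i,K_i$ on the $i$-th chain, with $C^{r+i}$ norms at most $2^{-i}\ve'$. The sums $H=\sum H_i$ and $K=\sum K_i$ converge in $C^\infty(\cM)$ and are flat on $\p\cM$. On the $i$-th chain all the other summands vanish to infinite order. Hence $F=\phi_K\circ\phi_H$ agrees there with $\phi_{K_i}\circ\phi_{H_i}$, together with its derivatives. This gives (1)--(3), and (4) holds when $\ve'$ is small. \qed

\begin{remark}\label{rem:dim}
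Proposition~\ref{prop:fill}(1) uses an embedding of $\Sigma$ in $\RR^n$, and Proposition~\ref{prop:fill}(2) uses one in $\RR^{n-1}$. This is the source of the dimension restrictions in Theorem~\ref{ThmA}.
\end{remark}

\section{Construction and Proof of Theorem~\ref{ThmB}}

We identify $\cD$ with $\Psi(\cD)$ and put $d=n-1$.

\subsection{The Start-up Diffeomorphism}

Write the unit cotangent bundle of $\Sigma$ as $Y=\Gamma\backslash\mathrm{PSL}_2(\RR)$, and let
\[
A_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
N^s_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
N^u_x=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Right multiplication by these matrices gives the geodesic flow $g_t$ and the stable and unstable horocycle flows. Let $X,e^s,e^u$ be their generators and $\alpha,\sigma^s,\sigma^u$ the dual coframe. Put $I=|\xi|$ and $y=(y',\zeta)$. Off the zero section, $\cN$ is $Y\times(0,\infty)\times\CC^{n-2}$, with
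\begin{equation}\label{eq:omega}
\omega=d(I\alpha)+\omega_0=dI\wedge\alpha+2I\,\sigma^u\wedge\sigma^s+\omega_0 ,
\end{equation}
where $\omega_0$ is the standard form in $y$. Let $E^c$ be the bundle spanned by $X$, $\p_I$ and the $\p_y$. This frame identifies $E^c$ with $\RR^{2d}$, on which $\omega$ induces a constant standard form $\omega_c$. We write tangent vectors as $h=(h^u,h^c,h^s)\in\RR\times\RR^{2d}\times\RR$.

For the $j$-th box choose a smooth function
\[
H_j=\beta_j(I)\,\lambda_j(|y'|^2)\,\chi_j(\zeta)
\]
as follows.
\begin{itemize}
\item $\beta_j=0$ on $[\rho_j^2,\infty)$, $\beta_j'>0$ on $(0,\rho_j^2)$, and $\beta_j'$ is flat at $0$.
\item $\lambda_j\ge0$ is positive exactly when $|y'|<\rho_j$.
\item $\chi_j\ge0$ is positive exactly on $\Int D_j$, is radial in area preserving coordinates in which $D_j$ is round, and equals $1$ near all earlier discs contained in $D_j$.
\item On some nonempty open subset of $\{\rho_1^2/4<I<\rho_1^2\}$, the function $H_1$ is affine in $I$ with positive slope and is independent of $y$.
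\end{itemize}
Each $H_j$ is supported in its box and extends by zero to a smooth function on $\cM$. Let $H=\sum\ve_jH_j$, where the $\ve_j>0$ decrease so fast that the sum converges in $C^\infty(\cM)$, $\|H\|_{C^r}\le\ve$, and $a:=\p_IH\le1$. Then $H$ is flat outside $\cD$. Our start-up diffeomorphism is
\[
f_0=\phi_H .
\]

Regard $H$ and $a$ as functions of $w=(I,y)\in(0,\infty)\times\CC^{n-2}$. Only finitely many $H_j$ are nonzero on each set $\{I\ge\theta\}$. Put
\[
U=\{a>0\},\qquad U_\theta=\{a>\theta,\ I>\theta\},\qquad\cW=Y\times U .
\]
By Definition~\ref{def:chain}, $U$ is connected. The sets $U_\theta$ are relatively compact in $U$ and exhaust it, and $\cW$ has full volume in $\cD$.

The supports of the differentials $d\chi_j$ are pairwise disjoint. So, in a neighborhood of each orbit, $H$ is a function of $I$, of $|y'|^2$ and of at most one radial coordinate in $\zeta$. It follows that $a$ is a first integral and that
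\[
f_0(v,w)=\big(g_{a(w)}v,\ \psi(w)\big),
\]
where $\psi$ preserves $I$ and rotates $y'$ and $\zeta$ by angles which depend on first integrals. Hence
\begin{equation}\label{eq:Df0}
Df_0(h^u,h^c,h^s)=\big(e^{a}h^u,\ C(w)h^c,\ e^{-a}h^s\big),
\end{equation}
and the iterates of $Df_0|E^c$ grow at most linearly, uniformly on each $Y\times U_\theta$. There is also a nonempty open set $U_0$, relatively compact in $U$, and a constant $a_0>0$ such that
\begin{equation}\label{eq:linear}
f_0=g_{a_0}\times\id\quad\text{on}\quad\cW_0:=Y\times U_0 .
\end{equation}
Indeed, all $H_j$ with $j\ge2$ vanish on the open set where $H_1$ is affine.

Next we fix the orbits along which we shall perturb. Conjugating $\Gamma$, we may assume that $\gamma(t)=\Gamma A_t$ is a closed geodesic. Let $\tau_*$ be its least period.

\begin{lem}\label{lem:homoclinic}
There are distinct nonclosed geodesic orbits $\gamma_i$ and numbers $\tau_i$, $i\ge0$, such that:
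\begin{enumerate}
\item $\gamma_i(t)$ lies on the unstable horocycle of $\gamma(t)$ and on the stable horocycle of $\gamma(t-\tau_i)$;
\item $\Omega=\gamma\cup\bigcup_i\gamma_i$ is compact, each $\gamma_i$ with $i\ge1$ is open in $\Omega$, and $\gamma_i(0)\to\gamma_0(0)$;
\item the $\tau_i$ with $i$ even generate a dense subgroup of $\RR/\tau_*\ZZ$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $b=(b_{kl})\in\Gamma$ outside the cyclic group generated by $A_{\tau_*}$. Since $\Gamma$ is discrete and torsion free, no entry of $b$ is zero. So $b=N^u_{u_0}A_{\tau_0}N^s_{s_0}$, where $e^{\tau_0/2}=|b_{11}|$, $u_0=b_{21}/b_{11}$ and $s_0=b_{12}/b_{11}$. In the same way write $bA_{i\tau_*}b=N^u_{u_i}A_{\tau_i}N^s_{s_i}$ for $i\ge1$, and set
\[
\gamma_i(t)=\Gamma N^u_{u_i}A_t=\Gamma N^s_{-s_i}A_{t-\tau_i}.
\]
This gives (1). Multiplying the matrices, we find that $u_i-u_0$ and $s_i-s_0$ are $O(e^{-i\tau_*})$, and
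\[
\tau_i=2\tau_0+i\tau_*+2\log\big|1+b_{12}b_{21}b_{11}^{-2}e^{-i\tau_*}\big| .
\]
For large $i$, the classes of the $\tau_i$ modulo $\tau_*$ are therefore distinct, and they converge. We discard finitely many indices $i\ge1$ and renumber. Then the orbits are distinct and (3) holds. Using the first formula for $\gamma_i(t)$ when $t\le\tau_i/2$, and the second when $t\ge\tau_i/2$, we see that the distance from $\gamma_i(t)$ to $\gamma_0$ tends to zero uniformly in $t$. This gives (2).
\end{proof}

Let $\Delta=\{\gamma(t)N^u_x:t\in\RR,\ |x|<x_0\}$, where $x_0$ is so small that $\Delta$ is an embedded annulus and $\gamma_0(0)\notin\overline\Delta$. This annulus is transverse to $e^s$, and $g_{-t}\Delta\subset\Delta$ for $t\ge0$. The horocycle flow is minimal \cite{Hed}. By compactness there are $L_0>0$ and $\vartheta\in(0,\frac1{10})$ with the following property:
\begin{equation}\label{eq:cross}
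\begin{gathered}
\text{every curve }[0,L_0]\to Y\text{ whose velocity satisfies}\\
\sigma^s=1\text{ and }\alpha^2+(\sigma^u)^2\le\vartheta^2\text{ meets }\Delta .
\end{gathered}
\end{equation}

\subsection{Further Properties of $f_0$ and Its Gentle Perturbations}

On $E^c$ we use the continuous norm
\[
|h^c|_z^2=\sum_{j\in\ZZ}e^{-|j|a(z)/5}\,\|Df_0^j(z)h^c\|^2 ,
\]
where $\|\cdot\|$ is the Euclidean norm in our frame. In this norm $C$ and $C^{-1}$ have norm at most $e^{a/10}$. Put $|h|^2=|h^u|^2+|h^c|_z^2+|h^s|^2$, and define
\[
\cC^u=\{|(h^c,h^s)|\le\vartheta|h^u|\},\qquad\cC^{cu}=\{|h^s|\le\vartheta|(h^u,h^c)|\}.
\]
The cones $\cC^s$ and $\cC^{cs}$ are defined by exchanging $u$ and $s$. Our first condition on a symplectomorphism $f$ of $\cW$ is the following, required at every $z\in\cW$ with $a=a(z)$.
\begin{itemize}
\item[(G1)] $Df(z)$ maps $\cC^u$ and $\cC^{cu}$ strictly into themselves, and multiplies the norms of their vectors by more than $e^{9a/10}$ and $e^{-a/5}$ respectively. The same holds for $Df(z)^{-1}$ and the cones $\cC^s$, $\cC^{cs}$.
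\end{itemize}
The map $f_0$ satisfies (G1), by \eqref{eq:Df0} and the convexity of the exponential.

The second condition concerns fields of flags. Let $\cP$ be the compact manifold of pairs $P=(P_1\subset P_2)$, where $P_2\subset\RR^{2d}$ is Lagrangian and $P_1$ is a hyperplane of $P_2$. A \emph{flag field} is a triple of smooth maps
\[
p:\cW\to\RR^{2d},\qquad q:\cW\to\RR,\qquad P:\cW\to\cP .
\]
It defines a vector field $e=(1,p,q)$. Let $e^\omega$ be the symplectic orthogonal of $e$. By \eqref{eq:omega}, the map $h\mapsto h^c-h^up$ induces a symplectic isomorphism
\begin{equation}\label{eq:quot}
e^\omega/\RR e\ \cong\ \RR^{2d}.
\end{equation}
The preimages of $P_1$ and $P_2$ are subspaces $V_1\subset V_2\subset T_z\cW$ which contain $e$. They have dimensions $n-1$ and $n$. The \emph{state} of the field at a point is the pair $(P,\bx)$, where
\[
\bx=\big(p,\ q,\ e(p),\ e(q),\ e(P),\ \Div e\big).
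\]
Here $e(\cdot)$ is the derivative along $e$, and the divergence is taken with respect to $m$.

Suppose that $Df\,e$ has positive first component $\mu$. Then $f$ pushes the field forward to a new flag field, defined by
\[
Df\,e=\mu\;\tilde e\circ f,\qquad\tilde P\circ f=BP ,
\]
where $B\in\mathrm{Sp}(2d,\RR)$ is the map induced by $Df$ through \eqref{eq:quot}. The subspaces $V_1,V_2$ are transported by $Df$. For any function $\varphi$, and since $f$ preserves $m$,
\begin{equation}\label{eq:push}
\tilde e(\varphi)\circ f=\mu^{-1}e(\varphi\circ f),\qquad
(\Div\tilde e)\circ f=\mu^{-1}\Div e+e(\mu^{-1}).
\end{equation}
So the new state at $f(z)$ is a smooth function of the old state at $z$ and of the $2$-jet of $f$ at $z$.

For $f_0$ we have $\mu=e^a$, $B=C$, $\tilde p=e^{-a}Cp$ and $\tilde q=e^{-2a}q$. The derivative along $e$ of a function of $w$ is $O(|p|)$. We measure $e(P)$ in the metric that $|\cdot|_z$ induces on the Grassmannians; in this metric $C$ has Lipschitz constant at most $e^{a/5}$. By \eqref{eq:push}, each of the last four entries of $\bx$ is therefore multiplied in norm by at most $e^{-4a/5}$, up to an error $O(|p|+|q|)$ with locally bounded constant.

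Fix a continuous function $\eta:U\to(0,\vartheta/2)$ which depends only on $\min(a,I)$ and is sufficiently small. Call a state \emph{admissible} if
\[
|p|,\ |q|\le\eta\qquad\text{and}\qquad|e(p)|,\ |e(q)|,\ |e(P)|,\ |\Div e|\le1 .
\]
Call a field admissible if all its states are. By the preceding estimates, $f_0$ satisfies the following condition.
\begin{itemize}
\item[(G2)] At every point, $f$ sends admissible states to states for which these inequalities are strict.
\end{itemize}
Fields with $p=0$, $q=0$ and constant $P$ have $\bx=0$, so they are admissible.

\begin{definition}
A function $K\in C_c^\infty(\cW)$ is \emph{gentle} if its support misses $\overline\Delta\times U$ and $\phi_K\circ f_0$ satisfies (G1) and (G2).
\end{definition}

At each point, (G1) and (G2) are open conditions on the $2$-jet of $f$. So all sufficiently $C^3$-small functions supported in a given compact subset of $(Y\setminus\overline\Delta)\times U$ are gentle. A finite sum of gentle functions with disjoint supports is gentle.

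\begin{lem}\label{lem:closed}
For each $\theta>0$ there is a closed manifold $\widehat\cW\supset Y\times U_\theta$, a smooth volume on it extending $m$, and a volume preserving diffeomorphism $\hat f_0$ extending $f_0|Y\times U_\theta$, with the following property. For every gentle $K$ supported in $Y\times U_\theta$, the map $\phi_K\circ\hat f_0$ is partially hyperbolic and center bunched. Its strong bundles are one-dimensional and lie in $\cC^s$ and $\cC^u$.
\end{lem}

\begin{proof}
Let $\chi(I)\in[0,1]$ be a smooth function equal to $0$ for $I\le\theta/4$ and to $1$ for $I\ge\theta/2$. Let $\hat\psi$ be the time-one map of the Hamiltonian $\chi(I)H(I,\cdot)$ in the variable $y$. It has compact support, so we may regard it as a map of a large torus $\mathbb T^{2d-1}$. Let $\hat a$ be a smooth function of $\chi(I)a$, with values in $(0,1]$, which equals $\chi(I)a$ when this is at least $\theta/2$. Put
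\[
\widehat\cW=Y\times\mathbb T^{2d-1},\qquad\hat f_0(v,w)=\big(g_{\hat a(w)}v,\hat\psi(w)\big).
\]
The density of $m$ depends only on $I$. Extend it to a positive function of $I$ on the torus; the resulting volume is invariant.

Define the norm and the cones for $\hat f_0$ by the same formulas as before. They agree with the old ones on $Y\times U_\theta$, so $\phi_K\circ\hat f_0$ satisfies (G1) everywhere, with $\hat a$ in place of $a$. The cone criterion gives a partially hyperbolic splitting. The central rates lie between $e^{-\hat a/5}$ and $e^{\hat a/5}$, and the strong rates lie beyond $e^{\pm9\hat a/10}$. Since $\frac25<\frac9{10}$, the center bunching inequalities of \cite{BW} hold.
\end{proof}

For a $C^2$ partially hyperbolic diffeomorphism of a closed manifold, the strong foliations $W^s$ and $W^u$ are absolutely continuous. Their compact pieces depend continuously on the map in the $C^1$ topology \cite{BP,HPS}. We shall also use the following theorem, which combines the Hopf argument with \cite[Theorem 5.1]{BW}.

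\begin{thm}[Burns--Wilkinson]\label{thm:BW}
Let $f$ be a $C^2$ volume preserving, partially hyperbolic, center bunched diffeomorphism of a closed manifold. If a measurable set is invariant under a positive power of $f$, then the set of its Lebesgue density points is a union of whole leaves of $W^s$, and also a union of whole leaves of $W^u$.
\end{thm}

\subsection{Special Gentle Perturbation with Nonzero Central Lyapunov Exponents}

Fix a Riemannian metric on $\cM$. Given a flag field, let $R_N(f)(z)$ be the logarithm of the norm of the map of lines
\[
Df^N(z):V_2/V_1\longrightarrow Df^NV_2/Df^NV_1 .
\]
This quantity is additive along orbits, and $|R_N(f)|\le N\log\max(\|Df\|,\|Df^{-1}\|)$. Similarly, for a matrix $B$ and $P\in\cP$, let $\|B\|_P$ be the Euclidean norm of the map $P_2/P_1\to BP_2/BP_1$.

\begin{prop}\label{prop:seed}
There are gentle functions $K_1$, arbitrarily small in $C^r$ and with support disjoint from $\Omega\times U$, with the following property. For some $N\in\NN$, the map $f_1=\phi_{K_1}\circ f_0$ satisfies
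\begin{equation}\label{eq:seed}
\int_\cW R_N(f_1)\,dm\ge2\qquad\text{for every admissible flag field.}
\end{equation}
\end{prop}

\begin{proof}
Choose $v_0\in Y\setminus(\Omega\cup\overline\Delta)$ whose unstable horocycle contains no periodic point of the geodesic flow. Use the coordinates $v=v_0N^s_sN^u_uA_t$ near a short segment
\[
\cS=\{|u|\le u_*,\ s=t=0\}
\]
which is disjoint from $\Omega\cup\overline\Delta$. A matrix computation gives
\begin{equation}\label{eq:coframe}
\sigma^u=e^t(du-u^2ds),\qquad\alpha=dt+2u\,ds,\qquad\sigma^s=e^{-t}ds .
\end{equation}
Fix $(I_0,y_0)\in U_0$ and put $c=(t,I-I_0,y-y_0)\in\RR^{2d}$. The coordinate fields $\p_c$ form our frame of $E^c$. Moreover,
\begin{equation}\label{eq:darboux}
e^u=e^{-t}\p_u,\qquad\omega=\omega_c+d(2Iu)\wedge ds .
\end{equation}
Let $J$ be the orthogonal complex structure of $\RR^{2d}$ for which Hamiltonian vector fields are $J\nabla$.

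\smallskip
\noindent\emph{Step 1: an isotropic family of shears.}
For a unit vector $\nu\in\RR^{2d}$, let $\cQ(\nu,P)$ be the coefficient of $\epsilon^2$ in $\log\|\Id+\epsilon J\nu\nu^T\|_P$. Let $V$ be an isotropic subspace of dimension $i$. Let $\mathbf a,\mathbf b\in\RR^i$ be the coordinates of the orthogonal projections of $\nu$ and $J\nu$ to $V$ in an orthonormal basis. The image of this basis has Gram matrix $\Id+\epsilon(\mathbf a\mathbf b^T+\mathbf b\mathbf a^T)+\epsilon^2\mathbf a\mathbf a^T$. So the coefficient of $\epsilon^2$ in the logarithm of the Jacobian on $V$ is
\[
\tfrac12\big(|\mathbf a|^2-\langle\mathbf a,\mathbf b\rangle^2-|\mathbf a|^2|\mathbf b|^2\big).
\]
Since $V\perp JV$, the entries of $\mathbf a$ and $\mathbf b$ are $2i$ orthonormal coordinates of $\nu$. On the unit sphere, $\nu_1^2$ has mean $1/(2d)$ and $\nu_1^2\nu_2^2$ has mean $1/(2d(2d+2))$. The mean of the coefficient above is therefore $i(2d+1-i)/(8d(d+1))$. Subtracting the case $i=d-1$ from the case $i=d$, we obtain
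\[
\int\cQ(\nu,P)\,d\nu=\frac1{4d(d+1)}\qquad\text{for every }P\in\cP .
\]
By compactness of $\cP$, there are finitely many unit vectors $\nu_j$ with $\min_P\sum_j\cQ(\nu_j,P)>0$.

Let $\chi(\bar c,\bar s)$ be a nonzero smooth function supported in $\{|\bar c|<1,\ |\bar s|<1\}$. For $\Lambda$ large consider the finitely many functions
\[
\Lambda^{-2}\chi\cos(\Lambda\langle\nu_j,\bar c\rangle),\qquad
\Lambda^{-2}\chi\sin(\Lambda\langle\nu_j,\bar c\rangle),
\]
and list them as $k_l$. Regard $k_l$ as a Hamiltonian in $\bar c$, with $\bar s$ a parameter. The derivative of its time-$\epsilon$ map is
\[
\Id+\epsilon S+\tfrac12\epsilon^2\big(S^2+(J\nabla k_l\cdot\nabla)S\big)+O(\epsilon^3),\qquad S=J\nabla^2k_l .
\]
For a cosine term, $S=-\chi\cos(\Lambda\langle\nu_j,\bar c\rangle)J\nu_j\nu_j^T+O(\Lambda^{-1})$, and likewise for a sine term. Since $\langle J\nu_j,\nu_j\rangle=0$, both $S^2$ and $(J\nabla k_l\cdot\nabla)S$ are $O(\Lambda^{-1})$. Hence the coefficients of $\epsilon^2$ in $\log\|\cdot\|_P$ add up, over all $l$, to $\chi^2\sum_j\cQ(\nu_j,P)+O(\Lambda^{-1})$.

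Choose smooth functions $b_l(u)$ with disjoint supports in $(-u_*,u_*)$, with $\int b_l=0$ and $\int b_l^2=1$. Put
\[
k(u,\bar c,\bar s)=\sum_lb_l(u)\,k_l(\bar c,\bar s).
\]
Write $\bar z=(u,\bar c,\bar s)$. Let $\Phi_1(\bar z,P)$ and $\Phi_2(\bar z,P)$ be the coefficients of $\epsilon$ and $\epsilon^2$ in $\log\|D_{\bar c}\phi_{\epsilon k(u,\cdot,\bar s)}\|_P$. The function $\Phi_1$ is linear in $J\nabla^2_{\bar c}k$. Fixing $\Lambda$ large enough, we get
\begin{equation}\label{eq:profile}
\int\Phi_1\,du=0,\qquad
\iint\Big(\min_{P\in\cP}\int\Phi_2\,du\Big)\,d\bar c\,d\bar s>0 .
\end{equation}
The function $k$ is now fixed.

\smallskip
\noindent\emph{Step 2: the perturbation and its rescaling.}
For small $\delta>0$ put $\bar c=c/\delta$ and $\bar s=s/\delta$, and define
\[
K_1=\epsilon\,\delta^2k(u,\bar c,\bar s).
\]
This function is supported in the tube $\cT=\{|u|\le u_*,\ |\bar c|\le1,\ |\bar s|\le1\}\subset\cW_0$. For small $\delta$ the tube misses $(\Omega\cup\overline\Delta)\times U$. For each such $\delta$, the function $K_1$ is gentle and as small as we like once $\epsilon$ is small.

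We have $g_{ja_0}\cS\cap\cS=\emptyset$ for all $j\ge1$. Otherwise $g_{-ja_0}$ would contract the unstable horocycle of $v_0$ into itself and would have a fixed point on it. So the least return time $T$ of $\cT$ under $f_0$ tends to infinity as $\delta\to0$.

Rescale tangent vectors by $\bar h=(h^u,h^c/\delta,h^s/\delta)$, and states accordingly:
\[
\bar p=p/\delta,\qquad\bar q=q/\delta,\qquad
\bar\bx=\big(\bar p,\bar q,e(\bar p),e(\bar q),e(P),\Div e\big).
\]
The matrix $B$ is not affected. In the coordinates $\bar z$, the following objects are smooth in $\delta$ up to and including $\delta=0$.
\begin{itemize}
\item The rescaled coframe. By \eqref{eq:coframe} it consists of $e^{\delta\bar t}(du-\delta u^2d\bar s)$, of $d\bar c$ with $2u\,d\bar s$ added to its $t$-entry, and of $e^{-\delta\bar t}d\bar s$.
\item The hyperplane $e^\omega$. Its equation is $\delta\,\omega_c(\bar p,\bar h^c)+2I(\bar h^s-\bar q\,\bar h^u)=0$.
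\item The Hamiltonian vector field of $\delta^2k$. By \eqref{eq:darboux}, $\omega=\delta^2\omega_{\bar c}+\delta\,d(2Iu)\wedge d\bar s$. At $\delta=0$ the vector field is $J\nabla_{\bar c}k$, with $u$ and $\bar s$ frozen.
\end{itemize}
So the action of $\phi_{K_1}$ on rescaled states is smooth in $(\epsilon,\delta,\bar z,P,\bar\bx)$, and it is the identity at $\epsilon=0$. From now on, constants in $O(\cdot)$ do not depend on $\epsilon$, on $\delta$ or on the field, unless indicated by a subscript. In particular:
\begin{equation}\label{eq:kick}
\text{if }|\bar\bx|\le1,\text{ then }\phi_{K_1}\text{ changes }|\bar\bx|\text{ by }O(\epsilon).
\end{equation}

Let $\Phi=\log\|B\|_P$, where $B$ is induced by $D\phi_{K_1}$. We claim that, for $|\bar\bx|\le1$,
\begin{equation}\label{eq:taylor}
\Phi=\epsilon\,\Phi_1+\epsilon^2\Phi_2+O\big(\epsilon|\bar\bx|+\epsilon^2\delta+\epsilon^3\big).
\end{equation}
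Since $\Phi=0$ at $\epsilon=0$, we may set $\bar p=\bar q=0$ at the cost of $O(\epsilon|\bar\bx|)$. At $\delta=0$ we then have $B=D_{\bar c}\phi_{\epsilon k(u,\cdot,\bar s)}$. It remains to check that the first order term does not depend on $\delta$.

Let $\sigma^c=(\alpha,dI,dy)$, and let $Z$ be the Hamiltonian field of $\delta^2k$. For $h\in E^c$, the vector $Bh$ equals $\sigma^c(D\phi_{K_1}h)+O_\delta(\epsilon^2)$, because the $u$-component of $D\phi_{K_1}h$ and the new value of $p$ are both $O_\delta(\epsilon)$. Now $d\sigma^c(\cdot,h)=0$, and $\sigma^c(Z)=J\nabla_c(\delta^2k)$ by \eqref{eq:omega}. Cartan's formula gives
\[
\p_\epsilon B|_{\epsilon=0}=J\nabla_c^2(\delta^2k)=J\nabla_{\bar c}^2k .
\]
This proves \eqref{eq:taylor}.

\smallskip
\noindent\emph{Step 3: the state on entering the tube.}
The set $\cW_0$ is invariant under $f_0$ and $\phi_{K_1}$. On it, by \eqref{eq:linear} and \eqref{eq:push}, $f_0$ has $B=\Id$ and multiplies $|\bar\bx|$ by at most $e^{-a_0}$. Fix $\delta$. The admissible states over $\overline{\cW_0}$ form a compact set, and $\phi_{K_1}$ moves them by $O_\delta(\epsilon)$. So if $\epsilon$ is small, then after a bounded number of iterations of $f_1$, every admissible field satisfies $|\bar\bx|\le1$ on $\cW_0$ for all later times.

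From then on \eqref{eq:kick} applies. When an orbit enters $\cT$, its previous visits took place at least $T,2T,3T,\dots$ steps earlier. Summing the geometric series, we find $j_0$, independent of the field, such that for $j\ge j_0$ the push-forward of any admissible field by $f_0\circ f_1^{\,j}$ satisfies
\begin{equation}\label{eq:entry}
|\bar\bx|=O(\epsilon\,e^{-a_0T})\qquad\text{on }\cT .
\end{equation}

\smallskip
\noindent\emph{Step 4: integration by parts.}
Consider a field satisfying \eqref{eq:entry}. Let $G(\bar z,P)$ be a fixed smooth function, supported in the interior of $\cT$, with $\int G\,du=0$. By \eqref{eq:darboux}, $G=e^u(G')$, where $G'=e^t\int_{-u_*}^uG\,du$ is also supported in the interior of $\cT$. Along the field,
\[
e\big[G'(\bar z,P(z))\big]=G(\bar z,P(z))+O(|\bar\bx|).
\]
The integral of the left side is $-\int G'\Div e\,dm$. Therefore
\begin{equation}\label{eq:parts}
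\int G(\bar z,P(z))\,dm=O(\epsilon\,e^{-a_0T})\,m(\cT).
\end{equation}
Apply this to $G=\Phi_1$ and to $G=\Phi_2-b_0(u)\int\Phi_2\,du$, where $b_0\ge0$ is a bump function on $(-u_*,u_*)$ with integral one. On $\cT$, the volume $m$ is a constant times $(1+O(\delta))\,du\,d\bar c\,d\bar s$. By \eqref{eq:profile}, \eqref{eq:taylor}, \eqref{eq:entry} and \eqref{eq:parts}, there is $c_1>0$, depending only on $k$, such that
\[
\int\Phi\,dm\ \ge\ \epsilon^2\,m(\cT)\,\big(c_1-O(\delta+\epsilon+e^{-a_0T})\big).
\]
Choose first $\delta$ and then $\epsilon$ so small that the right side is a positive number $c_2$.

On $\cW_0$, the function $R_N(f_1)$ is the sum of the values of $\Phi$ along the orbit, up to a bounded error due to the change of norm. Since $m$ is invariant, $\int_{\cW_0}R_N(f_1)\,dm\ge c_2N-\mathrm{const}$, uniformly over admissible fields.

On $\cW\setminus\cW_0$ we have $f_1=f_0$. There each orbit stays in a compact subset of $\cW$, and the products of the matrices $C$ and their inverses grow at most linearly. So $R_N/N\to0$ at each point, uniformly over admissible states. By bounded convergence, this region contributes $o(N)$, uniformly over admissible fields. Hence \eqref{eq:seed} holds for large $N$.
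\end{proof}

The next lemma shows that the conclusion is stable.

\begin{lem}\label{lem:robust}
There is a $C^1$ neighborhood $\cV$ of $f_1$ among the symplectomorphisms of $\cM$ with the following property. If $f\in\cV$ is smooth, preserves $\cW$, and satisfies {\rm(G1)} and {\rm(G2)}, then $f$ has no zero Lyapunov exponent on a subset of $\cW$ of positive volume.
\end{lem}

\begin{proof}
For fixed $N$, the function $R_N(f)$ on the compact bundle of flags of $T\cM$ depends continuously on $f$ in the $C^1$ topology. Choose $\cV$ so that $\int_\cW R_N(f)\,dm\ge1$ for all $f\in\cV$ and all admissible fields. By (G2), push-forwards of admissible fields are admissible. So
\begin{equation}\label{eq:growth}
\int_\cW R_{jN}(f)\,dm\ge j\qquad\text{for all }j\ge1\text{ and all admissible fields.}
\end{equation}

Suppose that almost every point of $\cW$ has a zero exponent. The Lyapunov spectrum is symmetric, so the space $E^{\le0}(z)$ of vectors with nonpositive forward exponent has dimension at least $n+1$. Consider the fields with $p=0$, $q=0$ and constant $P$, with $P_2$ fixed. Then $V_2(z)\cap E^{\le0}(z)$ contains a nonzero vector $h$.

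This vector is not a multiple of $e^u$. Indeed, by (G1), $\log|Df^je^u|$ is at least $\frac9{10}\sum_{i<j}a(f^iz)$. The Birkhoff averages of the positive function $a$ have a positive limit almost everywhere, and almost every orbit returns infinitely often to a compact subset of $\cW$, where the norms are comparable. So $e^u$ has positive exponent almost everywhere.

It follows that $h\notin V_1(z)$ for almost every choice of $P_1\subset P_2$. By Fubini's theorem, there is one $P_1$ such that, for almost every $z$, the line $V_2/V_1$ is spanned by a vector of nonpositive exponent. For this field $\limsup_jR_j(f)/j\le0$ almost everywhere. Since $R_j(f)/j$ is bounded, Fatou's lemma contradicts \eqref{eq:growth}.
\end{proof}

\subsection{Gentle Perturbations with Large Ergodic Components}

Say that a gentle function $K$ is \emph{sparse} if its support misses $\gamma\times U$, misses $\gamma_i\times U$ for all even $i$, and meets $\gamma_i\times U$ for only finitely many odd $i$. The function $K_1$ of Proposition~\ref{prop:seed} is sparse.

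\begin{prop}\label{prop:erg}
Let $K$ be sparse and supported in $Y\times U_\theta$. There are gentle functions $K'$, arbitrarily small in the $C^\infty$ topology and with support disjoint from that of $K$, such that $K+K'$ is sparse and $f'=\phi_{K+K'}\circ f_0$ has the following property. Every measurable set invariant under a positive power of $f'$ has zero or full measure in $Y\times U_\theta$.
\end{prop}

\begin{proof}
Since $U$ is connected, $\overline{U_\theta}$ lies in a connected finite union $U'$ of open coordinate cubes with $\overline{U'}\subset U$. Let $\chi(w)$ be a function with compact support in $U$, equal to $1$ near $\overline{U'}$. Choose $\theta'<\theta$ with $\supp\chi\subset U_{\theta'}$. Then $a>\theta'$ on $\supp\chi$.

\smallskip
\noindent\emph{Step 1: the perturbation.}
Let $\mathbf e$ range over the $2d-1$ coordinate vectors of the variable $w=(I,y)$. To each of the $2(2d-1)$ vectors $\mathbf e$ and $\sqrt2\,\mathbf e$ assign its own odd index $i$, and denote the vector by $\mathbf e_i$. Take these indices so large that $\gamma_i\times U$ misses $\supp K$ and $\gamma_i(0)\notin\overline\Delta$.

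Near $\gamma_i(0)$ use the coordinates $\gamma_i(0)N^s_sN^u_uA_t$. By Lemma~\ref{lem:homoclinic}(2), we can choose small disjoint coordinate boxes around these points with the following properties. They miss $\overline\Delta$, and their products with $U$ miss $\supp K$. The $i$-th box meets $\Omega$ only in its axis $\{u=s=0\}$, and this axis has length less than $\theta'$.

Let $\chi_i(u,s,t)$ be a cutoff function supported in the $i$-th box, equal to $1$ near its center and independent of $(u,s)$ near $u=s=0$. Let $l_i(t,y)$ be the linear function whose Hamiltonian field for $\omega_c$ is $\mathbf e_i$. Put
\[
K'=\epsilon\sum_i\chi_i(u,s,t)\,\chi(w)\,l_i(t,y).
\]
For small $\epsilon>0$, this function is gentle and as small as we wish, and $K+K'$ is sparse. By \eqref{eq:darboux}, the map $\phi=\phi_{K+K'}$ preserves each $\gamma_i\times U$. Moreover, for small $\epsilon$,
\begin{equation}\label{eq:transl}
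\phi(\gamma_i(t),w)=(\gamma_i(t),\,w+\epsilon\mathbf e_i)\qquad\text{for }w\in U'\text{ and }|t|\text{ small.}
\end{equation}

Extend $f'$ to the closed manifold given by Lemma~\ref{lem:closed} for $\theta'$. Let $A$ be invariant under a positive power of $f'$. The set $Y\times U_{\theta'}$ is invariant, so we may assume that $A$ is contained in it. Let $\hat A$ be the set of density points of $A$. It is a Borel set which agrees with $A$ up to a null set. By Theorem~\ref{thm:BW}, it is saturated by both strong foliations of $f'$.

\smallskip
\noindent\emph{Step 2: the trace of $\hat A$ on $\gamma\times U'$.}
The strong unstable bundle at a point is determined by the derivatives along its backward orbit. Backward orbits in $\Delta\times U_{\theta'}$ avoid $\supp(K+K')$. So the horocycle segments of $\Delta\times\{w\}$, for $w\in U_{\theta'}$, are strong unstable curves of $f'$. In the same way, short stable horocycle segments through points of $\gamma\times U_{\theta'}$ are strong stable curves of $f'$.

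Let $i$ be even. The orbit of $(\gamma_i(t),w)$ never meets $\supp(K+K')$. By Lemma~\ref{lem:homoclinic}(1), this point lies on the strong unstable leaf of $(\gamma(t),w)$ and on the strong stable leaf of $(\gamma(t-\tau_i),w)$. Hence $\hat A\cap(\gamma\times U_{\theta'})$ is invariant under a dense group of rotations of $\gamma$. Up to a null set of $\gamma\times U_{\theta'}$, it is therefore a product $\gamma\times U_A$.

Now let $i$ be one of our odd indices, and let $z=(\gamma_i(t),w)$ be as in \eqref{eq:transl}. One step of $f_0$ advances $t$ by more than the length of the axis of the box. So the points $f_0^{-j}(z)$ and $f_0^{\,j}(\phi(z))$, $j\ge1$, lie outside $\supp(K+K')$. Thus
\[
(f')^{-j}(\phi(z))=f_0^{-j}(z),\qquad(f')^{j}(\phi(z))=f_0^{\,j}(\phi(z))\qquad(j\ge1).
\]
Consequently $\phi(z)$ lies on the strong unstable leaf of $(\gamma(t),w)$ and on the strong stable leaf of $(\gamma(t-\tau_i),w+\epsilon\mathbf e_i)$. This holds for an interval of values of $t$. Hence, for almost every $w\in U'$,
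\[
w\in U_A\iff w+\epsilon\mathbf e_i\in U_A .
\]

Take $\epsilon$ much smaller than the cubes which make up $U'$. On an interval of length $(1+\sqrt2)\epsilon$, the translations by $\epsilon$ and $-\sqrt2\,\epsilon$ define an irrational rotation. So, in each cube, the indicator function of $U_A$ is almost everywhere independent of each coordinate. As $U'$ is connected, $U_A$ has zero or full measure in $U'$. Thus $\hat A$ has zero or full measure in $\gamma\times U'$.

\smallskip
\noindent\emph{Step 3: spreading along the strong foliations.}
The hypersurface $\Delta\times U'$ is smoothly fibered over $\gamma\times U'$ by strong unstable curves. So $\hat A$ has zero or full measure in $\Delta\times U'$.

Let $f=\phi_K\circ f_0$, extended to the same closed manifold. Outside $Y\times U_\theta$, the strong stable leaves of $f$ are horocycles with $w$ constant. Hence the strong stable leaves of $f$ through points of $Y\times U_\theta$ stay in $Y\times U_\theta$. Parametrize strong stable leaves so that $\sigma^s=1$. By continuity, if $\epsilon$ is small, the segment of parameter length $L_0$ of the leaf of $f'$ starting at any point of $Y\times U_\theta$ stays in $Y\times U'$. This segment is tangent to $\cC^s$, so it meets $\Delta\times U'$ by \eqref{eq:cross}, and it does so transversally.

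The strong stable foliation is absolutely continuous, so the leaves through a null subset of $\Delta\times U'$ fill a null set. Since $\hat A$ and its complement are both saturated by this foliation, one of them is null in $Y\times U_\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmB}}

Normalize $m(\cW)=1$, and let $(\varphi_i)$ be a dense sequence in the unit ball of $C^0(\cM)$. Take $K_1$ from Proposition~\ref{prop:seed}, with $\|K_1\|_{C^r(\cM)}\le\ve/2$, and take $\cV$ from Lemma~\ref{lem:robust}.

Suppose that $K_1,\dots,K_j$ have been chosen, with disjoint supports and sparse sum. Choose $\theta_j$ so that $Y\times U_{\theta_j}$ contains their supports and has measure greater than $1-1/(4j)$. Proposition~\ref{prop:erg} gives $K_{j+1}$. Put $f_{j+1}=\phi_{K_1+\dots+K_{j+1}}\circ f_0$.

For every $i$ and $l$, the limit of the Birkhoff averages of $\varphi_i$ under $f_{j+1}^{\,l}$ is almost everywhere constant on $Y\times U_{\theta_j}$. Its $L^1(\cW)$ distance from $\int_\cW\varphi_i\,dm$ is therefore less than $1/j$. So there is $N_j$ such that $g=f_{j+1}$ satisfies
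\begin{equation}\label{eq:birk}
\Big\|\frac1{N_j}\sum_{s=0}^{N_j-1}\varphi_i\circ g^{ls}-\int_\cW\varphi_i\,dm\Big\|_{L^1(\cW)}<\frac1j\qquad(1\le i,l\le j).
\end{equation}
This condition on $g$ is open in the $C^0$ topology.

At each step we take $K_{j+1}$ so small that the following hold in the limit. The series $K=\sum_jK_j$ converges in $C^\infty(\cM)$ and $\|K\|_{C^r}\le\ve$. The map
\[
f=\phi_K\circ\phi_H
\]
belongs to $\cV$ and satisfies \eqref{eq:birk} for every $j$. The function $K$ vanishes to infinite order outside $\bigcup_j\supp K_j\subset\cW$. This gives properties (1) and (4) of Theorem~\ref{ThmB}, and shows that $f$ preserves $\cW$.

Conditional expectation on the $f^l$-invariant sets is a contraction of $L^1(\cW)$, and it takes the same value on a function as on its Birkhoff averages. By \eqref{eq:birk}, the conditional expectation of each $\varphi_i$ is constant. Hence every positive power of $f$ is ergodic on $\cW$.

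The supports of the $K_j$ are disjoint. So at each point of $\cW$, the map $f$ has the same jet as $f_0$ or as one of the maps $\phi_{K_j}\circ f_0$. Therefore $f$ satisfies (G1) and (G2). By Lemma~\ref{lem:robust}, it has no zero exponent on a set of positive volume. By ergodicity, it has no zero exponent almost everywhere in $\cW$. This is property (2).

Finally we use Pesin's theorem \cite{Pesin}. It states that, for a $C^2$ diffeomorphism preserving a smooth measure, an ergodic component of positive measure with nonzero exponents is a finite union of cyclically permuted sets, on each of which the first return map is Bernoulli. If $\cM$ has boundary, we first extend $f$ by the identity to the double of $\cM$. Since all powers of $f$ are ergodic on $\cW$, there is only one such set. So $f$ is Bernoulli on $\cW$, which has full volume in $\Psi(\cD)$. This is property (3). \qed

\end{document}
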